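\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cro}[1]{\langle #1\rangle}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ul}{u^{\rm lin}}
\newcommand{\Hm}{\dot H^{-1/2}}

\begin{document}

\title[Very weakly dispersive Burgers equations]{Unconditional well-posedness and a Strichartz threshold for very weakly dispersive perturbations of Burgers' equation}
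\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a class of equations containing
\[\p_tu-D_x^\alpha\p_xu=\p_x(u^2),\qquad 0<\alpha\le1,\]
is locally well-posed in $H^s(\R)$ for $s>s_\alpha$, where $s_\alpha=\frac34(1-\alpha)$ if $\alpha\ge\frac1{15}$, and $s_\alpha<0.775$ however small $\alpha$ is. Uniqueness is unconditional when $\alpha\le\frac35$. A real transition occurs at $\alpha=\frac1{15}$. Below this value, solutions have the $L^2_tL^\infty_x$ regularity of free waves if $s>\frac56-2\alpha$, whereas this estimate is false for $\frac34(1-\alpha)<s<\frac56-2\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

We study the initial value problem on the line for a class of dispersive perturbations of Burgers' equation, modelled on the low dispersion Benjamin--Ono equation
\begin{equation}\label{fKdV}
\p_tu-D_x^\alpha\p_xu=\p_x(u^2),\qquad 0<\alpha\le1 .
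\end{equation}
Here $u$ is real valued and $D_x^\alpha$ has symbol $|\xi|^\alpha$. The value $\alpha=1$ gives the Benjamin--Ono equation, and $\alpha=\frac12$ describes the high frequencies of the Whitham equation with surface tension. The flow preserves the $L^2$ norm, and the scaling index is $\frac12-\alpha$.

Let us review what is known in $H^s(\R)$. For $\alpha<2$ the problem cannot be solved by Picard iteration \cite{MST}. For $1\le\alpha\le2$, gauge transformations originating in the work of Tao \cite{Ta} led to well-posedness in $L^2$ (see \cite{HIKK,IT1}) and then, by Ai and Liu \cite{AL}, for $s>\frac34(1-\alpha)$. When $\alpha=1$, integrability gives $s>-\frac12$ \cite{KLV}. Molinet and Zhu \cite{MZ} recently obtained unconditional uniqueness in $L^2$ for $\alpha>\frac{55}{38}$.

For $0<\alpha<1$, Linares, Pilod and Saut \cite{LPS} reached $s>\frac32-\frac{3\alpha}8$. Molinet, Pilod and Vento \cite{MPV1} lowered this to $s>\frac32-\frac{5\alpha}4$, with uniqueness in an auxiliary space contained in $L^2_tL^\infty_x$. In \cite{MPV2} they obtained, also on the torus, the thresholds
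\[
1-\tfrac{3\alpha}4\quad(\tfrac23\le\alpha\le1),\qquad \tfrac32(1-\alpha)\quad(\tfrac13\le\alpha\le\tfrac23),\qquad \tfrac32-\tfrac\alpha{1-\alpha}\quad(0<\alpha\le\tfrac13),
\]
with unconditional uniqueness if in addition $s>\frac12$. All these thresholds tend to $\frac32$ as $\alpha\to0$.

We work with the class of equations of \cite{MPV1},
\begin{equation}\label{dpB}
\p_tu+L_{\alpha+1}u=\p_x(u^2).
\end{equation}

\begin{hypothesis}\label{hyp}
The symbol of $L_{\alpha+1}$ is $i\omega$, with $\omega\in C^1(\R)\cap C^\infty(\R\setminus\{0\})$ real and odd. For large $\xi$, $|\omega^{(j)}(\xi)|\sim\xi^{\alpha+1-j}$ if $j\le2$, and $|\omega^{(j)}(\xi)|\lesssim\xi^{\alpha+1-j}$ if $j\ge3$.
\end{hypothesis}

This covers \eqref{fKdV}, the Whitham equation with surface tension and the Intermediate Long Wave equation. Define
\[
s_\alpha=\begin{cases}\frac34(1-\alpha)&\text{if }\frac1{15}\le\alpha\le1,\\[2pt]
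\frac16\big(2-3\alpha+\sqrt{7-18\alpha-9\al{}^2}\,\big)&\text{if }0<\alpha\le\frac1{15}.\end{cases}
\]
The second expression is the larger root of $(3s-\frac12)(2s-1+2\alpha)=(1+\alpha)(1-3\alpha)$.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp} with $0<\alpha\le1$, and let $s>s_\alpha$ and $r>0$. There exist $T>0$ and $\beta>\frac{1-\alpha}2$ such that every $u_0$ with $\|u_0\|_{H^s}\le r$ generates a solution of \eqref{dpB}
\[u\in C([0,T];H^s(\R))\cap L^2(0,T;W^{\beta,\infty}(\R)).\]
Moreover:
\begin{enumerate}
\item[(i)] The solution is unique in $L^\infty_TH^s\cap L^1_TL^\infty$. If $s>\frac12-\frac\alpha3$, which is automatic when $\alpha\le\frac35$, it is unique in $L^\infty_TH^s$.
\item[(ii)] The map $u_0\mapsto u$ is continuous from this ball into $C([0,T];H^s)$, and two solutions satisfy $\|u-v\|_{L^\infty_T\Hm}\le2\|u_0-v_0\|_{\Hm}$.
\item[(iii)] If $s>\frac56-2\alpha$, which is automatic when $\alpha\ge\frac1{15}$, then $\|u\|_{L^2_TW^{\gamma,\infty}}\le C(r,\gamma)$ for every $\gamma<s-\frac{1-\alpha}4$.
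\end{enumerate}
\end{theorem}

The exponent in (iii) is that of the linear equation. Our second result shows that the numbers $\frac1{15}$ and $\frac56-2\alpha$ in (iii) are optimal.

\begin{theorem}\label{lens}
Let $0<\alpha<\frac1{15}$ and $\frac34(1-\alpha)<s<\frac56-2\alpha$. There is $\gamma<s-\frac{1-\alpha}4$ with the following property. For all $T,r,\Lambda>0$, equation \eqref{fKdV} has a smooth solution on an interval $[0,T']\subset[0,T]$ with $\|u(0)\|_{H^s}\le r$ and $\|u\|_{L^2_{T'}W^{\gamma,\infty}}>\Lambda$.
\end{theorem}

\begin{remark}
For the Whitham equation with surface tension, \cite{MPV1} requires $s>\frac78$ and \cite{MPV2} requires $s>\frac34$. Theorem \ref{main} gives unconditional well-posedness for $s>\frac38$, a range that includes unbounded data. As $\alpha\to0$, $s_\alpha$ tends to $(2+\sqrt7)/6\approx0.774$.
\end{remark}

\begin{remark}
One would like the result of \cite{AL}, with the linear Strichartz regularity, to hold for all $\alpha>0$ and $s>\frac34(1-\alpha)$. By the two theorems, this is true exactly when $\alpha\ge\frac1{15}$. However, Theorem \ref{lens} is not an ill-posedness statement. For $\alpha<\frac1{15}$ we do not decide whether well-posedness alone persists in the interval $\frac34(1-\alpha)<s\le s_\alpha$, whose length is less than $0.025$.
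\end{remark}

We now describe the proof. A wave of frequency $N$ travels at speed $N^\alpha$ through the lower frequencies of $u$. The gauge of \cite{AL} removes their effect to first order. When $\alpha$ is small each order gains very little, so we solve the eikonal equation to arbitrarily high order by multilinear expressions in $u$. The resonant terms cannot be removed, and we keep them as a force $F$ acting on the frequency. Its main part is cubic, and it is integrable along rays because rays cross the low frequencies transversally. Wave packets then give the Strichartz estimate. For $\alpha<\frac1{15}$, pulses of frequency $N^{1/2}$ create a force strong enough to act as a row of lenses, and this proves Theorem \ref{lens}.

Several tools come from earlier work. The combination of a normal form with a gauge, and the use of $H^{-1/2}$ for the linearized equation, follow Ifrim and Tataru \cite{IT1}. Packets with an eikonal phase are used in \cite{AL}, integrability along the flow in \cite{MMT}, and frequency dependent time intervals in \cite{KT}. Our bilinear estimate is an interaction Morawetz argument as in \cite{PV,IT2,AL}. The modified energies, and the proof of continuity through uniform high frequency tails, are in the spirit of \cite{MPV1}. The uniqueness proof starts from the commutator of \cite{CET}. Trapped waves were used to disprove Strichartz estimates for rough metrics in \cite{ST}; here the trap has to be a solution of the equation.

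Section 2 contains notation and preliminary estimates. In Section 3 we construct approximate plane waves. Sections 4 and 5 give the estimates for one solution and for the difference of two solutions. The theorems are proved in Sections 6 and 7.

\section{Notation and preliminary estimates}

\subsection{Notation}
After multiplying $u$ by $-2$, and replacing $u(t,x)$ by $-u(t,-x)$ if necessary, the equation reads
\begin{equation}\label{eq}
\p_tu+i\omega(D)u+u\p_xu=0,\qquad D=-i\p_x,
\end{equation}
with $\omega',\omega''>0$ near $+\infty$. A smooth solution is one in $C([0,T];H^\infty)$. We use the following consequences of the classical energy method (see \cite{BS,S}). Each $u_0\in H^\infty$ generates a unique smooth solution $\Psi_t(u_0)$, which has constant $L^2$ norm and exists as long as its $H^3$ norm stays bounded. The flow is continuous on $H^\infty$. Its directional derivatives exist and solve the linearized equation.

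Fix an even cutoff $\varphi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Frequencies are dyadic. We set $P_{\le\nu}=\varphi_0(D/\nu)$, $P_1=P_{\le1}$, $P_\nu=P_{\le\nu}-P_{\le\nu/2}$ for $\nu\ge2$, and $u_\nu=P_\nu u$. The positive frequency part of $P_\nu$ is $P_\nu^+$. We split $\omega=\tilde\omega+\omega^\flat$, where $\omega^\flat(\xi)=\varphi_0(2\xi)\omega(\xi)$, so that $\tilde\omega$ is smooth. Also, $\p_x^{-1}f$ is the primitive of $f$ vanishing at $-\infty$, $\cro{f,g}=\int f\bar g$, and $\cK_N(x)=N\cro{Nx}^{-2}$. The norm of $W^{\beta,\infty}$ is $\|\cro D^\beta f\|_{L^\infty}$.

When a large frequency $N$ is fixed, $\xi$ ranges over $[2^{-10}N,2^{10}N]$. We write $a=O_\xi(B)$ if $|\p_\xi^ja|\lesssim_jN^{-j}B$ for all $j\ge0$. The sign $\lessapprox$ means $\lesssim$ up to a power of $\log N$. The letter $\delta$ denotes positive exponents that may change from line to line.

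\subsection{Multilinear forms}
Consider $\int_{k_1+\dots+k_n=0}m\prod\hat f_j(k_j)$, with $m$ supported in $|k_j|\sim\mu_j$ (in $|k_j|\lesssim1$ for a factor $u_1$). We call this form \emph{regular of size $A$} if, after a variable of largest frequency is eliminated, $|\p^am|\lesssim A\prod\mu_j^{-a_j}$ for all $a$. Expanding $m$ in a Fourier series, we write it as a rapidly convergent sum of integrals $A\int\prod h_j(D/\mu_j)f_j$, where the $h_j$ are modulated bump functions. It can therefore be treated as a product of translates of dyadic pieces. By duality, the same applies to multilinear operators.

\begin{lemma}\label{res}
Let $\sum_1^n k_j=0$, $|k_j|\sim\mu_j$, $\mu_1\ge\dots\ge\mu_n$ and $\mu_1\gg1$. Assume that $n=3$, or that $n=4$ and $\mu_4\ll\mu_3$. Then $\Omega=\sum\tilde\omega(k_j)$ satisfies $|\Omega|\sim\mu_1^\alpha\mu_3$, and $1/\Omega$ is regular of size $(\mu_1^\alpha\mu_3)^{-1}$. If $n=3$, then $k_3/\Omega$ is also regular of size $\mu_1^{-\alpha}$ on $|k_3|\lesssim1$.
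\end{lemma}

\begin{proof}
For $n=3$ (see \cite[Lemma 2.1]{MV}) we may assume $k_2\ge k_3>0$. Then $-\Omega=\int_0^{k_3}(\tilde\omega'(k_2+t)-\tilde\omega'(t))\,dt\sim k_2^\alpha k_3$. A fourth frequency changes $\Omega$ by $O(\mu_1^\alpha\mu_4)$. With $k_1$ eliminated, the mean value theorem shows that $\Omega$ is regular of size $\mu_1^\alpha\mu_3$, and that $\Omega/k_3$ is regular of size $\mu_1^\alpha$ if $n=3$. Take reciprocals.
\end{proof}

\subsection{Oscillatory integrals with rough phase}

\begin{lemma}\label{osc}
Let $q(x,\xi)=O_\xi(N^{1-\delta})$ be real and $\Phi(x,y,\xi)=\int_y^x(\xi+q)\,dx'$. Let $\chi(\xi)\ge0$ be a bump function at scale $N$.
\begin{enumerate}
\item[(i)] If $a=O_\xi(\cro{N(x-y)})$, then $|\int\chi ae^{i\Phi}d\xi|\lesssim\cK_N(x-y)$.
\item[(ii)] If $a=1+O_\xi(N^{-\delta}\cro{N(x-y)})$, then $\frac1{2\pi}\int\chi ae^{i\Phi}d\xi$ differs from the kernel of $\chi(D)$ by $O(N^{-\delta/4}\cK_N(x-y))$.
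\item[(iii)] If $y$ is fixed and $a=O_\xi(B(x))$, then $\int\chi|\cro{f,ae^{i\Phi}}|^2d\xi\lesssim\|Bf\|_{L^2}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\p_\xi\Phi|\sim|x-y|$ and $\Phi=O_\xi(N|x-y|)$. Each integration by parts in $\xi$ therefore gains $\cro{N(x-y)}^{-1}$. This proves (i), and also (ii) where $N|x-y|\ge N^{\delta/4}$. Elsewhere use $|ae^{i\Phi}-e^{i(x-y)\xi}|\lesssim N^{-\delta}\cro{N(x-y)}$. Part (iii) follows from (i) by expanding the square.
\end{proof}

\section{Approximate plane waves}

In Sections 3--5 we assume that $\frac34(1-\alpha)<s<1$, that $\frac{1-\alpha}2<\beta<1$, and that $u$ is a smooth solution of \eqref{eq} on $[0,T]$, $T\le1$, with
\begin{equation}\label{boot}
\|u\|_{L^\infty_TH^s}+\|b\|_{L^2_T}\le\Lambda,\qquad b(t)=\sup_\nu\nu^\beta\|u_\nu(t)\|_{L^\infty}.
\end{equation}
Constants may depend on $\Lambda$, but the exponents $\delta$ do not. With $\sigma=(\frac12-s)_+$ we have $\|u_\nu\|_{L^\infty}\lesssim\nu^{\frac12-s}\le\nu^\sigma$, and
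\begin{equation}\label{num}
2\sigma<\alpha,\qquad 2s>1-\alpha,\qquad 2\beta>1-\alpha,\qquad 2s+\beta>2(1-\alpha).
\end{equation}
Let $\epsilon>0$ be sufficiently small, and let $N\ge N_0(\Lambda,\epsilon)$. Choose a dyadic $M\sim N^{1-\epsilon}$ and set
\[
u_l=P_{\le M}u,\quad u_h=u-u_l,\quad \theta=(M/N)^\alpha,\quad c=\omega'(\xi),\quad \rho(t)=N^{-\delta}(1+b(t)^2).
\]

\subsection{An algebra of multilinear terms}
For $S\subset\{1,\dots,n\}$ let $k_S=\sum_{j\in S}k_j$. A \emph{block} is either $\omega^\flat(k_S)$, or a function $h(k_{S_1}/\lambda,\dots,k_{S_r}/\lambda)$ with $\lambda\ge1$ and $h$ in a bounded subset of $C_c^\infty(\R^r)$. A \emph{term} is an expression
\[\cT=a(\xi)\,\Pi_m(u,\dots,u),\qquad a=O_\xi([\cT]),\]
where $\Pi_m$ is the $n$-linear multiplier whose symbol $m$ is a product of boundedly many blocks. We call $[\cT]$ its coefficient. On the support of $m$ we require $\cro{k_j}\sim\mu_j$, with $M\gtrsim\mu_1\ge\dots\ge\mu_n$, and we require $\sum k_j$ to lie in the support of some $P_\kappa$. We put $\mu_3=0$ if $n\le2$. All sums of terms below have $\lessapprox1$ members and bounded degree.

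A product of terms is a sum of terms. Since $\omega^\flat\in H^1$, the symbol $m$ is the Fourier transform of a measure of bounded mass, whose mass outside a ball of radius $L$ is $O(L^{-1/2})$. Hence a term can be estimated like a product of translates of the $u_{\mu_j}$.

We write the equation as
\[\p_tu=-i\omega(D)u-\tfrac12\p_x(u^2-u_h^2)-\tfrac12\p_x(u_h^2),\]
and split accordingly $\p_t\cT=\cD_1\cT+\cD_2\cT+\cD_3\cT$. The operator $\cD=\cD_1+\cD_2$ only creates inputs of frequency $\lesssim M$.

\begin{lemma}\label{deriv}
$\cD_1\cT$ is a sum of terms with the same frequencies as $\cT$ and coefficient $\mu_1^\alpha(\kappa+\mu_3)[\cT]$. Next, $\cD_2\cT$ is a sum of terms with $n+1$ input frequencies $\mu_j'$, where $\mu_1'\gtrsim\mu_1$, with the same $\kappa$, and with coefficient $(\kappa+\mu_3')[\cT]$.
\end{lemma}

\begin{proof}
The operator $\cD_1$ multiplies $m$ by $-i\sum\omega(k_j)$. A substitution in the $j$-th input costs $\mu_j$, and gives $\mu_1'\gtrsim\mu_1$, $\mu_3'\gtrsim\mu_3$. So both claims are clear unless $\mu_1\sim\mu_2\gg\kappa+\mu_3$. In that case $|k_1+k_2|\lesssim\kappa+\mu_3$, and the first claim follows from
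\[\omega(k_1)+\omega(k_2)=(k_1+k_2)\int_0^1\omega'(-k_2+t(k_1+k_2))\,dt .\]
For the second claim, only the substitutions in the first two inputs that create a frequency $|k_0|\ll\mu_1$ remain. The subtraction of $u_h^2$ does not affect them.

If a block involves a set $S$ containing exactly one of the indices $1,2$, then its scale is $\gtrsim\mu_1$, since otherwise $m=0$. Thus $m=h(k/\mu_1)\,m'(k_1+k_2,k_3,\dots,k_n)$, with $h$ a bump function and $m'$ a product of blocks. The two substitutions add up to $-im'(k_0+k_1+k_2,k_3,\dots,k_n)$ times
\[(k_0+k_1)\,h\Big(\frac{k+k_0e_1}{\mu_1}\Big)+(k_0+k_2)\,h\Big(\frac{k+k_0e_2}{\mu_1}\Big).\]
By Taylor's formula, this is a combination of $2k_0+k_1+k_2$ and $k_0$, each multiplied by a block of scale $\mu_1$. Both factors are $O(\kappa+\mu_3')$.
\end{proof}

\subsection{The phase and the amplitude}
Let $\omega_N$ be $\omega$ times a bump function at scale $N$ that is supported in the positive frequencies $\sim N$ and equals $1$ on $[2^{-11}N,2^{11}N]$. For $\iota\in\{0,1\}$ put
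\[iH^\iota=i\omega_N(D)+u_l\p_x+\tfrac\iota2(\p_xu_l).\]
The operator $H^1$ is symmetric. Let $\fs(n)=M^{-\alpha\min(n,3)-\sigma(n-3)_+}$. We call a sum of terms \emph{small} if each of them has $[\cT]\lessapprox\theta\fs(n)$. Products of small expressions are small, and a small expression is $\lessapprox N^{-\alpha}M^\sigma$ pointwise.

\begin{proposition}\label{phase}
There are real functions $q,F,\cR$ and complex functions $A^\iota$ of $(t,x,\xi)$ such that, with $p=\xi+q$ and $J=\p_\xi p$, the following hold.
\begin{enumerate}
\item[(a)] $q/N$ is small and $A^\iota=1+O_\xi(N^{-\delta})$. Both $\p_xq/N$ and $\p_xA^\iota$ are $O_\xi(N^{1-\alpha-\beta}b)$.
\item[(b)] $\p_tp+\p_x(\omega(p)+u_lp)=FJ+\p_x\cR$, where $\cR=O_\xi(\rho)$ and $F,\p_x\cR=O_\xi(N\rho)$.
\item[(c)] Let $\phi$ be real with $\p_x\phi=p$. Set $R=\p_t\phi+\omega(p)+u_lp-\cR$, so that $\p_xR=FJ$. Then $\psi^\iota=A^\iota e^{i\phi}$ satisfies
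\[(\p_t+iH^\iota)\psi^\iota=(iR+O_\xi(\rho))\psi^\iota .\]
If $h$ or $1-h$ is a fixed bump function, and $h$ vanishes on a fixed neighbourhood of $\xi/N$, then $h(D/N)\psi^\iota=O_\xi(N^{-20})\psi^\iota$.
\item[(d)] $F=\tilde F+\cE/J$, where $\cE$ is a sum of terms with $[\cT]\le N^{-30}M^{-\sigma n}$, and $\tilde F$ is a sum of terms of two types:
\begin{align*}
\text{\rm I: }&\ \kappa=1,\quad [\cT]\lessapprox N^{1-\alpha}M^{-\sigma(n-2)_+};\\
\text{\rm II: }&\ n\ge3,\quad\kappa\le\theta^{-1}N^{-\alpha}V\mu_3,\quad[\cT]\lessapprox\theta^{-2}N^{1-3\alpha}V\mu_3M^{-\sigma(n-3)}.
\end{align*}
Here $V=\mu_1^\alpha+M^\sigma$. For both types, $\mu_1\sim\mu_2$ if $n\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: classes of terms.} We use two choices of a speed $V$ and a weight $\fw$:
\begin{align*}
&\text{for the phase,}&&V=\mu_1^\alpha+M^\sigma,&&\fw(n,\mu_1)=N^{1-2\alpha}M^{-\alpha}V^{(3-n)_+}M^{-\sigma(n-3)_+};\\
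&\text{for the amplitude,}&&V=M^\alpha,&&\fw(n,\mu_1)=\mu_1\theta\fs(n).
\end{align*}
In both cases $\mu_1^\alpha\lesssim V\lesssim\theta N^\alpha$ and $\fw\lesssim N\theta\fs(n)$. Also, for $\mu\lesssim\mu'\lesssim M$,
\[\fw(n,\mu)\lesssim V(\mu')\fw(n+1,\mu'),\qquad\fw(n,\mu)\fs(n')\lesssim\fw(n+n',\mu').\]
Let $\cQ_j$ and $\cS_j$ consist of the sums of terms satisfying, respectively,
\[[\cT]\lessapprox\theta^j\fw,\qquad[\cT]\lessapprox\theta^j(N^\alpha\kappa+\theta^{-1}V\mu_3)\fw .\]
Call a term \emph{resonant} if $\kappa=1$ or $N^\alpha\kappa\le\theta^{-1}V\mu_3$. Such a term has $\kappa\lesssim1+\mu_3$, so $\mu_1\sim\mu_2$ if $n\ge2$. Let $\cF_j$ consist of the sums of resonant terms of $\cS_j$. Then $\theta^{-j}N^{-1}\cQ_j$ is small, and Lemma \ref{deriv} and the inequalities above give
\begin{equation}\label{rules}
\begin{gathered}
\cD\cQ_j\subset\cS_{j+1},\qquad\cQ_j\cdot\text{small}\subset\cQ_{j+1},\qquad\cF_j\cdot\text{small}\subset\cS_{j+1},\\
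\cQ_j+N^\alpha\p_x\cQ_j\subset\cS_j\subset\cF_j+c\,\p_x\cQ_j .
\end{gathered}
\end{equation}

\emph{Step 2: first approximation of the phase.} Fix a large integer $j_0$ and let
\begin{equation}\label{defE}
\cE(q,F)=\cD q+\p_x\Big(\sum_{j=1}^{j_0}\frac{\omega^{(j)}(\xi)}{j!}q^j+u_l(\xi+q)\Big)-F(1+\p_\xi q).
\end{equation}
Set $L=\tilde\omega(D)/D$, $a_1=-\xi/c$, $a_2=a_1/c$, $a_3=-(a_1+\omega''(\xi)a_1^2)/(2c)$, and
\[q_0=a_1u_l+a_2Lu_l+a_3u_l^2,\qquad F_0=-a_1i\omega^\flat(D)u .\]
Both $q_0/N$ and $F_0/N$ are small. A direct computation gives
\[\cE(q_0,F_0)=\tfrac{a_1}2\p_x\big(u_l^2-P_{\le M}(u^2-u_h^2)\big)+a_2\cD Lu_l+a_3\cD(u_l^2)+\p_x\mathcal P-F_0\p_\xi q_0 .\]
Here $\mathcal P$ is a sum of monomials with $n\ge2$ factors $u_l$, of which $\ell\ge3-n$ carry $L$. Their coefficients are $N^{1+\alpha(1-n-\ell)}\mu_1^{\alpha\ell}$.

We claim that $\cE(q_0,F_0)\in\cS_0$. The expressions $a_2\cD Lu_l$, $a_3\cD_1(u_l^2)$, $\p_x\mathcal P$ and $F_0\p_\xi q_0$ have coefficients at most $\kappa N^{1-2\alpha}\mu_1^{\alpha(3-n)_+}N^{-\alpha(n-3)_+}$, which is enough. The first expression vanishes when $u$ is replaced by $u'=P_{\le M/8}u$. Its terms thus have $\mu_1\sim M$ and coefficient $\kappa N^{1-\alpha}\sim N^\alpha\kappa\fw$. The same replacement turns $a_3\cD_2(u_l^2)$ into $-\frac23a_3\p_x(u'^3)\in\cS_0$. By Lemma \ref{deriv}, the difference consists of terms with $\mu_1\sim M$ and coefficient $N^{1-2\alpha}(\kappa+\mu_3)$. These also lie in $\cS_0$, and the claim follows.

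\emph{Step 3: iteration.} Suppose that $q\in q_0+\cQ_0$ and $F\in F_0+\cF_0$ are real, and that $\cE(q,F)\in\cS_j$. Write $\cE(q,F)=F'-c\p_xq'$, with $F'\in\cF_j$ and $q'\in\cQ_j$ real. Then, by \eqref{rules},
\[\cE(q+q',F+F')=\cD q'+N^\alpha\p_x(q'\cdot\text{small})-F'\p_\xi(q+q')-F\p_\xi q'\in\cS_{j+1}.\]
After a bounded number of steps we obtain $q$, $\tilde F$ and $\cE=\cE(q,\tilde F)$ as in (d). The terms of type II are those of $\cF_0$ with $\theta^{-1}V\mu_3\ge N^\alpha$. The symbols in this construction do not depend on $u$.

\emph{Step 4: estimates for the phase.} To bound $\p_xq$, use $\mu_1\|u_{\mu_1}\|_{L^\infty}\lesssim M^{1-\beta}b$. Pointwise, a term of type I is $\lessapprox N^{1-\alpha}(1+b^2)$. A term of type II is
\[\lessapprox\theta^{-2}N^{1-3\alpha}V\mu_1^{1-2\beta}M^\sigma b^2\lesssim N^{1-\alpha+\sigma}b^2.\]
Hence $F=O_\xi(N\rho)$.

Next we show that
\begin{equation}\label{D3}
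\p_x^{-1}\cD_3\cT=O_\xi(\rho)\quad\text{whenever $\cT/N$ is small.}
\end{equation}
Suppose that $\p_x(u_h^2)$ occupies the $j$-th input. If $n=1$, or if $\mu_j$ is much larger than the other input frequencies, then $\p_x^{-1}$ compensates for the derivative. This gives the bound $N^{1-\alpha}M^{-2\beta}b^2$, up to logarithms. Otherwise $\mu_j\lesssim\mu_i$ for some $i\ne j$. Placing $u_{\mu_i}$ and one factor $u_h$ in $L^2$, we bound the $L^1$ norm by $N^{1-\alpha}M^{1-\alpha-2s-\beta}b$. By \eqref{num}, both bounds are acceptable for small $\epsilon$.

Define $\cR$ as $\p_x^{-1}\cD_3q$ plus the remainder of the Taylor expansion of $\omega(p)$ in \eqref{defE}. This remainder and its $x$-derivative are $O_\xi(N^{-20})$ if $j_0$ is large. Since $\cD_3q$ has frequency $\lesssim M$, Bernstein's inequality completes the proof of (b).

\emph{Step 5: the amplitude.} We now use the second weight, and look for $A^\iota=\exp(i\p_x^{-1}r)$. Let
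\[\mathcal G(r)=\cD r+\p_x\Big(\sum_{j=1}^{j_0}\frac{\omega^{(j)}(\xi)}{j!}\big((D+q+r)^j1-q^j\big)+u_lr+\frac\iota2Du_l\Big).\]
Both $Dq/N$ and $N^{-\alpha}Du_l$ lie in $\cQ_0$, and $D/N$ maps $\cQ_j$ into $\cQ_{j+1}$. So \eqref{rules} gives $\mathcal G(0)\in\cS_0$, and
\[\mathcal G(r+r')-\mathcal G(r)-c\p_xr'\in\cS_{j+1}\qquad\text{for } r\in\cQ_0,\ r'\in\cQ_j .\]
The linear part of $\mathcal G(0)$ is $\p_x^2\ell(D)u$, where $\ell(D)u$ has coefficients $\lessapprox1$. Start from $r_0=-c^{-1}\p_x\ell(D)u_1$. The linear part of $\mathcal G(r_0)$ is $\p_x^2\ell(D)(u-u_1)+\p_xO_\xi(N^{-\delta})$, and we set the last summand aside. All other linear terms, now and later, have $\kappa\ge2$.

Iterate as in Step 3, removing the nonresonant terms and setting the resonant ones aside. The latter have $n\ge2$ and $\mu_1\sim\mu_2$. Their $L^1_x$ norms are $\lessapprox M^{-\alpha}\mu_1^{1-2s}$ if $n=2$, and $\lessapprox M^{-2\alpha}\mu_1^{2-2s-\beta}b$ if $n\ge3$. By \eqref{num}, both are $O(\rho)$. After a bounded number of steps we have $r\in\cQ_0$ with $\p_x^{-1}\mathcal G(r)=O_\xi(\rho)$.

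The primitives of $r_0$ and of the terms of $r$ with $\kappa\sim\mu_1$ are $\lessapprox N^{-\alpha}M^\sigma$. The other terms have $\mu_1\sim\mu_2$, and their $L^1$ norms are $\lessapprox N^{-\alpha}M^{-\alpha}\mu_1^{1-2s}$. Also $r$ obeys the same bound as $\p_xq/N$. This proves (a).

Finally, insert the Taylor expansion of $e^{-ix\xi}\psi^\iota$ in the convolution defining $\omega_N(D)\psi^\iota$. Since $(D+q+r)^j1=O_\xi(N^{j(1-\delta)})$, we get
\[\omega_N(D)\psi^\iota=\Big(\sum_{j=0}^{j_0}\frac{\omega^{(j)}(\xi)}{j!}(D+q+r)^j1+O_\xi(N^{-20})\Big)\psi^\iota .\]
The same argument applies to $h(D/N)$. Therefore
\[(\p_t+iH^\iota)\psi^\iota=i\big(R+\cR+\p_x^{-1}(\cD_3r+\mathcal G(r))+O_\xi(N^{-20})\big)\psi^\iota,\]
and (c) follows from \eqref{D3}.
\end{proof}

From now on $\Phi(x,y,\xi)=\int_y^xp$. We also need to modulate these waves.

\begin{lemma}\label{comm}
Let $1\le K\le N$, $Y=\int_y^xJ$, and $|a^{(j)}(z)|\lesssim K^j\cro{Kz}^{-2}$ for $j\le3$. Then
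\[i[\omega_N(D),a(Y)]\psi^1=\big(\omega'(p)Ja'(Y)-\tfrac i2\omega''(p)J^2a''(Y)+e\big)\psi^1,\]
where $|e|\lesssim(N^{\alpha-2}K^3+KN^{-\beta}b)\cro{KY}^{-2}$. If $a=g(K\cdot)$ with a fixed $g\in C_c^\infty$, this bound holds in the sense of $O_\xi$.
\end{lemma}

\begin{proof}
The commutator is $\int\check\omega_N(z)\,(a(Y(x-z))-a(Y(x)))\,\psi^1(x-z)\,dz$. Put $B=N^{1-\alpha-\beta}b$. By Proposition \ref{phase}(a),
\[\psi^1(x-z)=\psi^1(x)e^{-izp}\big(1+O(B|z|\cro{Nz})\big),\qquad Y(x-z)=Y-zJ+O(Bz^2).\]
Expand $a(Y-zJ)$ to second order, and use $|\check\omega_N(z)|\lesssim_jN^{2+\alpha}\cro{Nz}^{-j}$. In the last case of the statement, each $\xi$-derivative costs at most $N^{-1}\cro{Nz}^C$.
\end{proof}

\section{Estimates for a smooth solution}

Let $\chi$ and $Q$ be bump functions at scale $N$, with values in $[0,1]$. We take $\chi=1$ on $[N/4,4N]$ and $Q=1$ on $[N/32,32N]$, with supports in $[N/8,8N]$ and $[N/64,64N]$. Put $m_N=\sup_{\nu\gtrsim N}\|u_\nu\|_{L^\infty_TL^2}$. A \emph{wave} of frequency $N$ is a function $v$ with Fourier support in that of $Q$. Its \emph{size} is $\|v\|_{L^\infty_TL^2}+\|(\p_t+iH^1)v\|_{L^1_TL^2}$.

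\subsection{Reduction to waves}

\begin{lemma}\label{wave}
{\rm(i)} There is $U=Q(D)u+\sum_{\lambda\gtrsim N}B_\lambda$, with Fourier support in that of $Q$, such that
\begin{equation}\label{eqU}
\p_tU+i\omega(D)U+\p_x(u_lU)=f+g,\qquad\|f\|_{L^1_TL^2}\lesssim N^{-\delta}m_N .
\end{equation}
Here $\|g\|_{L^\infty_TL^2}\lesssim N^2m_N$, and $\hat g$ vanishes on $[N/16,16N]$. For some probability measures $\pi_\lambda$,
\begin{equation}\label{Bl}
|B_\lambda|\lesssim\lambda^{-\delta}\pi_\lambda*|u_{\sim\lambda}|,\qquad\|B_\lambda\|_{L^2_TL^\infty}\lesssim\lambda^{-\frac\alpha2-\delta}m_N .
\end{equation}
{\rm(ii)} There is a wave $v$ such that
\begin{gather}
\|v-\chi(D)u\|_{L^\infty_TL^2}+\|(\p_t+iH^1)v\|_{L^1_TL^2}\lesssim N^{-\delta}m_N,\label{v1}\\
|P_N^+U|\lesssim\cK_N*(|v|+N^{-10}|U|).\label{v2}
\end{gather}
Both $v$ and $N^{-10}U$ are waves of size $\lesssim m_N$.
\end{lemma}

\begin{proof}
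(i) We have $\p_tu+i\omega(D)u+\p_x(u_lu)=\frac12\p_x(u_l^2-u_h^2)$, and $Q(D)u_l^2=0$. Let $g=\p_x[u_l,Q(D)]u$. We cancel the contribution of $u_h^2$ by adding $B(u_h,u_h)$, where $B$ has symbol
\[\frac{(k_1+k_2)Q(k_1+k_2)}{2(\omega(k_1+k_2)-\omega(k_1)-\omega(k_2))}.\]
Let $B_\lambda$ be the part whose larger input has frequency $\lambda\gtrsim N$. The other input has frequency $\lambda'\gtrsim\lambda N^{-\epsilon}$. By Lemma \ref{res}, each piece is regular of size $N^\epsilon\lambda^{-\alpha}$. Then \eqref{Bl} follows from Bernstein's inequality and \eqref{num}.

To estimate $f$, it is enough to consider $N^\epsilon\lambda^{-\alpha}h(f_1f_2)$, where $h$ is a bump multiplier at scale $N$, and $f_1,f_2$ are dyadic pieces of $u$ of frequencies $\lambda,\lambda'$. Put $a=P_{\le\lambda}u$ and $e_i=(\p_t+i\omega(D)+a\p_x)f_i$. The usual commutator estimate gives $\|e_1\|_{L^2}\lesssim\lambda^{1-\beta}b\,m_N$ and $\|e_2\|_{L^\infty}\lesssim\lambda'^{1-2\beta}b^2$. The contribution to $f$ is $N^\epsilon\lambda^{-\alpha}$ times
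\[h\big(e_1f_2+f_1e_2+(\p_xa)f_1f_2-\p_x((a-u_l)f_1f_2)\big)+\p_x[u_l,h](f_1f_2).\]
Its $L^2$ norm is $\lesssim N^{C\epsilon}\lambda^{1-\alpha-2\beta}b^2m_N$, which can be summed.

(ii) Let $\Pi$ be the operator with kernel $\frac1{2\pi}\int\chi\,\psi^1(x,\xi)\overline{\psi^0(y,\xi)}\,d\xi$, and let $v=Q(D)\Pi U$. The equation $(\p_t+iH^0)\psi=0$ is adjoint to \eqref{eqU}. So $(\p_t+iH^1)\Pi U=\Pi(f+g)+\Pi'U$, where the kernel of $\Pi'$ contains the additional factor
\[i(R(x)-R(y))+O_\xi(\rho)=O_\xi(\rho\cro{N(x-y)}).\]
By Lemma \ref{osc}, $\Pi'$ has norm $O(\rho)$ on $L^2$, and $E=Q(D)\Pi-\chi(D)$ has kernel $O(N^{-\delta}\cK_N)$. The last assertion of Proposition \ref{phase}(c) shows that $\Pi g$ and $[H^1,Q(D)]\Pi U$ are $O(N^{-10}m_N)$ in $L^2$. This proves \eqref{v1}.

Choose bump multipliers $\chi_0=P_N^+,\chi_1,\dots,\chi_j$, supported where $\chi=1$, each equal to $1$ near the support of the previous one. By the same assertion, the kernel of $\chi_iE(1-\chi_{i+1})$ is $O(N^{-10}\cK_N)$. Hence
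\[\chi_iU=\chi_iv-\chi_iE\chi_{i+1}U+O(N^{-10}\cK_N*|U|).\]
Iterating with $j\delta\ge10$ gives \eqref{v2}.
\end{proof}

\subsection{Energy estimate}
An \emph{envelope} is a positive nonincreasing sequence $(e_\nu)$ such that $e_\nu\lesssim e_{2\nu}$, $\|u_0\|_{L^2}\lesssim e_1$ and $\|P_\nu u_0\|_{L^2}\lesssim e_\nu$. For example, $e_\nu=\nu^{-s}$ is an envelope.

\begin{proposition}\label{energy}
For $N\ge N_0$,
\begin{equation}\label{en}
\|\chi(D)u\|_{L^\infty_TL^2}\le\|\chi(D)u_0\|_{L^2}+CN^{-\delta}m_N .
\end{equation}
Consequently $\|u_\nu\|_{L^\infty_TL^2}\lesssim e_\nu$ for every envelope.
\end{proposition}

\begin{proof}
Since $H^1$ is symmetric, \eqref{en} follows from \eqref{v1}. The number $Z=\sup_\nu\|u_\nu\|_{L^\infty_TL^2}/e_\nu$ is finite because $u$ is smooth. Use \eqref{en} for $\nu\ge N_1$, and conservation of the $L^2$ norm for $\nu<N_1$. This gives $Z\le C(N_1)+CN_1^{-\delta}Z$. Take $N_1$ large.
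\end{proof}

\subsection{Bilinear estimate}
A \emph{ray} is a $C^1$ curve $\gamma$ with $\dot\gamma\gtrsim N^\alpha$. Translates and convex combinations of rays are rays.

\begin{proposition}\label{trans}
For every envelope and every ray,
\begin{align}
\|u_\mu(t,\gamma(t))\|_{L^2_T}&\lesssim N^{-\frac\alpha2}e_\mu&&\text{if }\mu\lesssim M,\label{ray}\\
\sup_y\|u_N\,u_\mu(\cdot+y)\|_{L^2_TL^2}&\lesssim N^{-\frac\alpha2}e_Ne_\mu&&\text{if }\mu\ll N.\label{bil}
\end{align}
\end{proposition}

\begin{proof}
Suppose that $\p_t\varrho_i+\p_xj_i=f_i$ for $i=1,2$. Differentiating $\iint_{x>y}\varrho_1(x)\varrho_2(y)$ gives
\begin{equation}\label{mor}
\Big|\iint(j_1\varrho_2-\varrho_1j_2)\,dx\,dt\Big|\lesssim\prod_{i=1,2}\big(\|\varrho_i\|_{L^\infty_TL^1}+\|f_i\|_{L^1_TL^1}\big).
\end{equation}
For a wave $v$ of frequency $N$, the density $|v|^2$ has source $2\operatorname{Re}(\bar v(\p_t+iH^1)v)$ and flux $u_l|v|^2+j(v,\bar v)$. The symbol of $j$ is
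\[\frac{\omega(k_1)-\omega(k_2)}{k_1-k_2}=\sqrt{\omega'(k_1)\omega'(k_2)}+(k_1-k_2)\,j'(k_1,k_2),\]
where $j'$ is smooth at scale $N$ and has size $N^{\alpha-1}$.

Let $\varrho_1$ be either $\delta_{\gamma(t)}$, with flux $\dot\gamma\varrho_1$, or the density of a wave of frequency $N$ and size $1$. Let $\varrho_2$ be the density of a wave of size $1$ and frequency $\mu\le N/C_1$. Put $\mathcal I=\sup_y\iint\varrho_1\varrho_2(\cdot+y)$. For every translate of $\varrho_2$, the term $\varrho_1j_2$ contributes $O(\mu^\alpha\mathcal I)$ to \eqref{mor}. In the second case, the parts of $j_1$ containing $u_l$ and $j'$ contribute $O((N^{\alpha-\delta}+N^{\alpha-1}\mu)\mathcal I)$, since $\varrho_2$ has frequency $\lesssim\mu$. The main part of $j_1$ is $\dot\gamma\varrho_1$ or $|\sqrt{\omega'}(D)v|^2$. The supremum of its contribution over the translates is $\gtrsim N^\alpha\mathcal I$. For large $C_1$ we conclude that $\mathcal I\lesssim N^{-\alpha}$.

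Let $r_\mu^2=\sup_y\iint\varrho_1|u_\mu(\cdot+y)|^2$. If $\mu$ is bounded, the same argument with $\varrho_2=u_\mu^2$ and $j_2=0$ gives $r_\mu\lesssim N^{-\alpha/2}e_\mu$. If $\mu$ is large, we apply \eqref{v2} and \eqref{Bl} at frequency $\mu$, using the second bound of \eqref{Bl} for $\lambda>N/C_1$. We obtain
\[r_\mu\lesssim N^{-\frac\alpha2}e_\mu+\sum_{\mu\lesssim\lambda\le N/C_1}\lambda^{-\delta}r_\lambda .\]
The sum can be absorbed in $\sup_\mu r_\mu/e_\mu$, so $r_\mu\lesssim N^{-\alpha/2}e_\mu$. This proves \eqref{ray}. Applying \eqref{v2} and \eqref{Bl} at frequency $N$ then gives \eqref{bil}, which is trivial for $N<N_0$.
\end{proof}

\subsection{Refined Strichartz estimate}
Let $K=N^\varkappa$, where
\begin{equation}\label{kap}
\tfrac{1-\alpha}2<\varkappa<1,\qquad\text{and}\quad(1+\alpha)(1-3\alpha)<(3s-\tfrac12)(\alpha+\varkappa)\ \text{ if }s>\tfrac12 .
\end{equation}

\begin{lemma}\label{force}
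For small $\epsilon$ we can write $F=F^\flat+F^\sharp$, with $F^\flat=O_\xi(N\rho)$ real, $\p_xF^\flat=O_\xi(K^2\mathsf f)$ and $F^\sharp=O_\xi(K\mathsf f)$. Here $\mathsf f=\mathsf f(t,x)$ satisfies $\int_0^T\mathsf f(t,\gamma(t))\,dt\lesssim N^{-\delta}$ on every ray.
\end{lemma}

\begin{proof}
We distribute the terms between $F^\flat$ and $F^\sharp$, and then take real parts. Put $\cE/J$ in $F^\sharp$, and the terms of type I in $F^\flat$. By \eqref{ray}, the integrals of the latter along rays are $\lessapprox N^{1-3\alpha/2}\le K^2N^{-\alpha/2}$.

For a term of type II let $\lambda=N^{-\alpha}V\mu_3\lesssim\mu_3$. Put it in $F^\flat$ if $\lambda\le K$, and in $F^\sharp$ otherwise. Use \eqref{ray} for the first two inputs and $L^\infty$ for the others. The contribution to $\int\mathsf f$ is $\lessapprox\theta^{-3}\Gamma$, where
\[\Gamma=N^{1-3\alpha}\mu_1^{-2s}\mu_3^{\frac12-s}\min(\lambda/K,\lambda^2/K^2).\]
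It suffices to bound $\Gamma$ by a negative power of $N$ that does not depend on $\epsilon$.

If $s\le\frac12$, then $\Gamma\lesssim N^{\frac52-3\alpha-3s}K^{-1}\le N^{-1/4}$. If $s>\frac12$, then $N^\alpha\lambda\sim X:=\mu_1^\alpha\mu_3$. With $e=(3s-\frac12)/(1+\alpha)$ we have
\[\mu_1^{-2s}\mu_3^{\frac12-s}=X^{-e}(\mu_3/\mu_1)^{2s-\alpha e}\le X^{-e}.\]
The resulting bound is a piecewise power of $X\in[1,N^{1+\alpha}]$. It is thus largest at $X=1$, $X=N^\alpha K$ or $X=N^{1+\alpha}$. Its values there are
\[N^{1-5\alpha}K^{-2},\qquad N^{1-3\alpha}(N^\alpha K)^{-e},\qquad N^{\frac52-3\alpha-3s}K^{-1}.\]
By \eqref{kap}, all three are negative powers of $N$.
\end{proof}

\begin{proposition}\label{stri}
If \eqref{kap} holds, then $\|u_N\|_{L^2_TL^\infty}\lesssim N^{\varkappa/2}e_N$ for every envelope.
\end{proposition}

\begin{proof}
Let $v$ be a wave of size $1$, and let $I$ be an interval of length at most $\tau=N^{1-\alpha-\epsilon}K^{-2}$. We shall prove that
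\begin{equation}\label{short}
\|v\|_{L^2(I;L^\infty)}^2\lessapprox N^{1-\alpha}K^{-1}.
\end{equation}
Summing over $O(1/\tau)$ intervals gives $\|v\|_{L^2_TL^\infty}^2\lessapprox KN^\epsilon$. Since \eqref{kap} is an open condition, the proposition then follows from Lemma \ref{wave}.

\emph{The trajectories.} Put $c_*=\omega'(p)+u_l$, and consider on $I$ the flow
\[\dot y=c_*(t,y,\xi),\qquad\dot\xi=-F^\flat(t,y,\xi),\]
with initial frequencies in $[2^{-8}N,2^8N]$. Along it $\xi$ varies by $O(N^{1-\delta})$, and $y(t)$ is a ray. Differentiating Proposition \ref{phase}(b) in $\xi$ gives
\begin{equation}\label{J}
\p_tJ+\p_x(c_*J)=O_\xi(\rho).
\end{equation}
Hence the measure $J\,dy\,d\xi$ changes at the rate $O(\rho)$, and the Jacobian of the flow is comparable to $1$.

Suppose that two trajectories satisfy $|y_1-y_2|\lesssim1/K$ at two times $t,t'\in I$. We claim that, between these times,
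\begin{equation}\label{sep}
|\xi_1-\xi_2|\lesssim\frac{N^{1-\alpha}}{K|t-t'|}.
\end{equation}
Let $d=\int_{y_2}^{y_1}J(x,\xi_1)\,dx$ and $\zeta=\xi_1-\xi_2$. By \eqref{J}, $\dot d=a\zeta+O(\rho|d|)$ with $a\sim N^{\alpha-1}$. By Lemma \ref{force}, $|\dot\zeta|\lesssim\rho|\zeta|+K^2\ell|d|$, where $\int\ell\,dt\lesssim N^{-\delta}$. Put $Z=\sup|\zeta|$. Then $\sup|d|\lesssim K^{-1}+N^{\alpha-1}|t-t'|Z$, so the oscillation of $\zeta$ is $O(N^{-\delta}(Z+K))$. If $Z\le K$, then \eqref{sep} holds because $|t-t'|\le\tau$. Otherwise $\zeta$ has a constant sign and $|\zeta|\ge Z/2$. Integrating the equation for $d$ gives \eqref{sep}.

\emph{The packets.} Let $g\in C_c^\infty$ be real with $\int g^2=1$. With $Y=\int_y^xJ$, put
\[G(t,x;y,\xi)=K^{\frac12}g(KY)A^1e^{i\Phi},\qquad C(t,y,\xi)=\cro{v,G}.\]
Along a trajectory, \eqref{J} gives $(\frac d{dt}+c_*\p_x)Y=O_\xi(\rho|x-y|)$. Up to a real function of $(t,y,\xi)$, the potential $R$ and the variation of $\xi$ contribute the factor
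\[R(x)-R(y)+\dot\xi\,Y=\int_y^x\big(F(x')-F^\flat(y)\big)J\,dx'.\]
So Proposition \ref{phase}(c) and Lemmas \ref{comm} and \ref{force} give
\[\Big(\frac d{dt}+iH^1\Big)G=i\lambda G+E,\qquad E=K^{\frac12}O_\xi\big(\mathsf r(t,y)\cro{K(x-y)}^{-2}\big)e^{i\Phi},\]
where $\lambda=\lambda(t,y,\xi)$ is real and
\[\mathsf r=\cK_K*\mathsf f+\rho+N^{\alpha-1}K^2+KN^{-\beta}b .\]
Since $KN^{-\beta}\tau^{1/2}\le N^{\frac{1-\alpha}2-\beta}$, we have $\int_I\mathsf r(t,\gamma(t))\,dt\lesssim N^{-\delta}$ on every ray.

Let $\tilde\chi$ be a bump function supported in $[2^{-7}N,2^7N]$ and equal to $1$ on the support of $Q$. Lemma \ref{osc}(ii) gives
\[v=\frac1{2\pi}\iint\tilde\chi\,C\,G\,dy\,d\xi+O(N^{-\delta}\cK_N*|v|).\]
We absorb the error, using $\cK_K*\cK_N\lesssim\cK_K$. With the dual form of Lemma \ref{osc}(iii), we obtain
\begin{equation}\label{frame}
\begin{gathered}
\|v\|_{L^\infty}\lesssim K^{\frac12}\sup_x\iint_{|y-x|\lesssim1/K}\tilde\chi|C|\,dy\,d\xi,\\
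\cK_K*|v|^2\lesssim\cK_K*\int\tilde\chi|C|^2d\xi .
\end{gathered}
\end{equation}

Write $z_t$ for the trajectory starting from $z$, and let $C^*(z)=\sup_{t\in I}|C(t,z_t)|$. Since $H^1$ is symmetric,
\[\Big|\frac d{dt}|C|\Big|\le|\cro{(\p_t+iH^1)v,G}|+|\cro{v,E}|.\]
We apply the Cauchy--Schwarz inequality in $t$ with the weight $\mathsf r$, then Lemma \ref{osc}(iii), and then \eqref{frame}. This yields
\[\|C^*\|_{L^2}^2\lesssim1+N^{-\delta}\int_I\!\int\mathsf r\,(\cK_K*|v|^2)\,dy\,dt\lesssim1+N^{-\delta}\|C^*\|_{L^2}^2 .\]
The middle expression is finite, so $\|C^*\|_{L^2}\lesssim1$.

By \eqref{frame}, it remains to bound, for an arbitrary measurable function $x(t)$, the operator
\[C^*\mapsto K^{\frac12}\int_{|y_t-x(t)|\lesssim1/K}C^*(z)\,dz\]
from $L^2_z$ to $L^2(I)$. By \eqref{sep}, its $TT^*$ kernel is $O(\min(N,N^{1-\alpha}K^{-1}|t-t'|^{-1}))$. Schur's test gives \eqref{short}.
\end{proof}

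\section{Estimates for the difference of two solutions}

We estimate the linearized equation
\begin{equation}\label{lin}
\p_tw+i\omega(D)w+\p_x(uw)=0 .
\end{equation}

\begin{proposition}\label{linest}
There is $T_0(\Lambda)>0$ such that, if $T\le T_0$, every smooth real solution of \eqref{lin} satisfies $\|w\|_{L^\infty_T\Hm}\le2\|w(0)\|_{\Hm}$.
\end{proposition}

\begin{proof}
If the right side is finite, so is the left side, by Duhamel's formula. We normalize the left side to $1$. For $w$ we use homogeneous dyadic pieces, so that $\|w_{\le\lambda}\|_{L^2}\lesssim\lambda^{1/2}$ and $\|w_{\le\lambda}\|_{L^\infty}\lesssim\lambda$. We have
\begin{equation}\label{dE}
\frac12\frac d{dt}\|w\|_{\Hm}^2=\int u\,w\,\p_x|D|^{-1}w .
\end{equation}
The symmetrized symbol is $\frac i2(\operatorname{sgn}k_1+\operatorname{sgn}k_2)$, where $k_1,k_2$ are the frequencies of $w$. So \eqref{dE} is a sum of regular forms of size $1$ in $(u_{\sim N},w_N,w_\mu)$, with $\mu\le N$.

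The forms with $N\le N_1$ contribute $O(TN_1^{2})$ after integration in time. Those with $N>N_1$ and $\mu\le1/N$ contribute $O(N_1^{-1/2})$. We cancel the others by subtracting from the energy regular forms $\mathcal C$ of size $N^{-\alpha}\mu^{-1}$, given by Lemma \ref{res}. They satisfy $|\mathcal C|\lesssim N^{\frac12-\alpha-s}$. The error caused by $\omega^\flat$ obeys the same bound.

Consider any regular form in $u$ and $w$ with largest frequency $N$, written as $\int\prod f_j$. The nonlinear part of its time derivative is a sum of terms of three kinds:
\begin{itemize}
\item[(T)] the form gains a factor $\nu u_\nu$, with $1\le\nu\lesssim N$;
\item[(W)] a factor $w_\lambda$ is replaced by $\lambda P_\lambda(u_\nu w_{\lesssim\nu})$, with $\nu\gtrsim\lambda$;
\item[(U)] a factor $u_\lambda$ is replaced by $\lambda P_\lambda(u_\nu u_{\sim\nu})$, with $\nu\gtrsim\lambda$.
\end{itemize}
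Indeed, let $f_j$ have frequency $\lambda_j$. Apart from (W) and (U), the nonlinear part of $\p_tf_j$ is $-u_{\ll\lambda_j}\p_xf_j$ plus a commutator of kind (T). Replacing each $u_{\ll\lambda_j}$ by $P_{\le N}u$ creates terms of kind (T). What remains is $\int\p_xP_{\le N}u\prod f_j$, again of kind (T).

\smallskip\noindent\emph{Quartic terms.} All bounds below are integrated in time. For (T) and (W) with $\nu\ll N$, we apply \eqref{bil} to $u_Nu_\nu$ and put $w_N$ in $L^2$. For (W) with $\nu\gg N$, we apply \eqref{bil} to $u_\nu u_N$ and put $w_{\lesssim\nu}$ in $L^2$. We obtain respectively
\[N^{\frac12-\frac{3\alpha}2-s}\nu^{1-s}\quad\text{and}\quad N^{1-\alpha-s}\nu^{\frac{1-\alpha}2-s}.\]
Both are $O(\max(N,\nu)^{-\delta})$, because $s>\frac34(1-\alpha)$. When (W) acts on $w_\mu$ with $\nu\sim N$, we put both factors $u$ in $L^2_TL^\infty$ and get $N^{1-\alpha-2\beta}$.

The remaining terms are (T) with $\nu\sim N$, (W) acting on $w_N$ with $\nu\sim N$, and (U). We now let $N$ denote their largest frequency. They are regular forms in $(u_N,u_{\sim N},w_\lambda,w_\mu)$ of size $N^{1-\alpha}\mu^{-1}$, with $\mu\gtrsim1/N$. The sum over $\lambda\lesssim\mu$ is again $O(N^{1-\alpha-2\beta})$. If $\lambda\gg\mu$, Lemma \ref{res} lets us cancel the term by a regular form $\mathcal C'$ of size $N^{1-2\alpha}(\lambda\mu)^{-1}$. Both $\mathcal C'$ and its $\omega^\flat$ error are $O(N^{1-2\alpha-2s})$.

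\smallskip\noindent\emph{Quintic terms.} These come from $\mathcal C'$. For (T) and (W) with $\nu\lesssim N$, put the two original factors $u$ in $L^2$ and $u_\nu$ in $L^2_TL^\infty$. For (W) with $\nu\gg N$, apply \eqref{bil} to $u_\nu u_N$, and put $w_{\lesssim\nu}$ in $L^2$ and $u_{\sim N}$ in $L^2_TL^\infty$. For (U), put $u_\nu$ and $u_{\sim\nu}$ in $L^2$. The three bounds are
\[N^{2-2\alpha-2s-\beta},\qquad N^{1-2\alpha-s-\beta}\nu^{\frac{1-\alpha}2-s},\qquad N^{2-2\alpha-\beta}\nu^{-2s}.\]
By \eqref{num}, each is at most a negative power of the largest frequency.

The sums over the lower frequencies cost only logarithms. We conclude that $1\le\|w(0)\|_{\Hm}^2+C(TN_1^2+N_1^{-\delta})$. Choose $N_1$ large, and then $T_0$ small.
\end{proof}

Suppose now that all the solutions with data on the segment between $u_0,v_0\in H^\infty$ satisfy \eqref{boot}. Integrating along this segment gives
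\begin{equation}\label{lip}
\|\Psi_t(u_0)-\Psi_t(v_0)\|_{\Hm}\le2\|u_0-v_0\|_{\Hm},\qquad0\le t\le\min(T,T_0).
\end{equation}

\section{Proof of Theorem \ref{main}}

Fix $s_\alpha<s<1-\frac\alpha2$ and $s'\ge s$. We treat data in $H^{s'}$, on a time interval that depends only on their $H^s$ norm. This is enough, because all the thresholds in the theorem are less than $1-\frac\alpha2$.

\subsection{A priori estimates on smooth solutions}\label{apriori}
The definition of $s_\alpha$ gives $2s-1+\alpha>\frac{1-\alpha}2$. If $s>\frac12$, it also gives
\[(1+\alpha)(1-3\alpha)<(3s-\tfrac12)(2s-1+2\alpha).\]
Indeed, this is trivial for $\alpha\ge\frac13$. For $\alpha<\frac13$ the right side increases with $s$, and at $s=\frac34(1-\alpha)$ it exceeds the left side by $\frac18(1+\alpha)(15\alpha-1)$. We can therefore choose $\varkappa$ satisfying \eqref{kap}, and $\beta$ with $\frac{1-\alpha}2<\beta<s-\frac\varkappa2$.

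Let $u$ be a smooth solution with $\|u_0\|_{H^s}\le r$ that satisfies \eqref{boot}. Above a frequency $N_1\ge N_0$ we use Propositions \ref{energy} and \ref{stri}. Below it we use the equation and Bernstein's inequality. This gives
\[\|u\|_{L^\infty_TH^s}+\|b\|_{L^2_T}\le C_0r+C_\Lambda\big(N_1^{-\delta}+T^{\frac12}N_1^3\big),\]
where $C_0\ge1$ does not depend on $\Lambda$. Take $\Lambda=2C_0r+2$, then $N_1$ large, and then $T=T(r)\le T_0$ small. The right side is at most $\Lambda/2$. By continuity, \eqref{boot} holds as long as the solution exists in $[0,T]$.

Proposition \ref{energy} with $e_\nu=\nu^{-s'}\|u_0\|_{H^{s'}}$ now gives, for every $s'\ge s$,
\begin{equation}\label{tail}
\begin{gathered}
\|u\|_{L^\infty_TH^{s'}}\lesssim\|u_0\|_{H^{s'}},\\
\|P_{\ge N}u\|_{L^\infty_TH^{s'}}\lesssim\|P_{\gtrsim N}u_0\|_{H^{s'}}+N^{-\delta}\|u_0\|_{H^{s'}}.
\end{gathered}
\end{equation}
The case $s'=3$ shows that the solution exists on all of $[0,T]$. Thus \eqref{lip} holds for smooth data in the ball.

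\subsection{Existence and continuity of the solution map}
Let $u_0\in H^{s'}$. By \eqref{lip}, the solutions $\Psi_t(P_{\le n}u_0)$ form a Cauchy sequence in $C([0,T];H^{-1/2})$. By \eqref{tail}, their high frequencies are uniformly small in $H^{s'}$. They therefore converge in $C([0,T];H^{s'})$ to a solution $u$. The bounds \eqref{lip}, \eqref{tail} and that of Proposition \ref{stri} pass to the limit.

The distance in $H^{-1/2}$ between $u(t)$ and $\Psi_t(P_{\le n}u_0)$ is $O(n^{-1/2})$, uniformly on the ball. For fixed $n$, $\Psi_t(P_{\le n}u_0)$ depends continuously on $u_0$. So the solution map is continuous with values in $C([0,T];H^{-1/2})$. A convergent sequence in $H^{s'}$ has uniformly small tails, and (ii) follows from \eqref{tail}.

If $s>\frac56-2\alpha$, then \eqref{kap} holds for every $\varkappa\in(\frac{1-\alpha}2,1)$. Proposition \ref{stri} then gives (iii).

\subsection{Uniqueness}
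Let $u\in L^\infty_TH^s$ be a distributional solution, taken weakly continuous in time. Under either assumption in (i), $\|u_\nu(t)\|_{L^\infty}\le\mathsf a(t)\nu^\vartheta$ for some $\mathsf a\in L^1_T$. Here $\vartheta=0$ in the first case and $\vartheta=\sigma$ in the second. In both cases
\begin{equation}\label{uq}
\tfrac12-\alpha-s+\sigma+\vartheta<0 .
\end{equation}
We shall approximate $u$ by smooth approximate solutions.

The function $P_{\le n}u$ solves \eqref{eq} with the source $-\frac12\p_x\Pi_d(u,u)$, where
\[d(k_1,k_2)=\varphi_0\Big(\frac{k_1+k_2}n\Big)-\varphi_0\Big(\frac{k_1}n\Big)\varphi_0\Big(\frac{k_2}n\Big).\]
This symbol vanishes if $k_1k_2=0$, if $\max|k_j|\le n/2$, or if $|k_1+k_2|\ge4n$. Put $u^n=P_{\le n}u+B_n(u,u)$, where $B_n$ has symbol
\[\frac{(k_1+k_2)(1-\varphi_0(k_1+k_2))\,d(k_1,k_2)}{2(\tilde\omega(k_1+k_2)-\tilde\omega(k_1)-\tilde\omega(k_2))}.\]
By Lemma \ref{res}, its dyadic pieces with larger input frequency $\nu\gtrsim n$ are regular of size $\nu^{-\alpha}$. Up to powers of $\log n$, we thus have $\|B_n(u,u)\|_{L^2}\lesssim n^{\sigma-\alpha-s}$ and $\|P_{\le n}u\|_{L^\infty}+\|B_n(u,u)\|_{L^\infty}\lesssim n^\vartheta\mathsf a$. In particular $u^n$ is bounded in $H^s$, and $u^n(t)\to u(t)$ in $L^2$.

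The function $u^n$ has frequency $\lesssim n$ and solves \eqref{eq} with the source
\begin{align*}
f_n={}&-\tfrac12\p_xP_1\Pi_d(u,u)-2B_n(i\omega^\flat(D)u,u)\\
&+\p_x\big(B_n(u,u)(P_{\le n}u+\tfrac12B_n(u,u))\big)-B_n(\p_x(u^2),u).
\end{align*}
We claim that $f_n\to0$ in $L^1_T\Hm$. The first two terms are $O(n^{-s})$. The third tends to zero by \eqref{uq}. The last is a sum of cubic terms with input frequencies $\nu_1\ge\nu_2\ge\nu_3$, where $\nu_1\gtrsim n$. They have size at most $\nu_1^{1-\alpha}$ and output frequency $\kappa$, with $1\lesssim\kappa\lesssim n$.

If $\nu_1\sim\nu_2$, the inequality $\|P_\kappa f\|_{\Hm}\lesssim\|f\|_{L^1}$, valid on dyadic annuli, gives the bound $\nu_1^{1-\alpha-2s+\vartheta}\mathsf a$. Otherwise $\kappa\sim\nu_1$, and an $L^2$ estimate gives $\nu_1^{\frac12-\alpha-s+\sigma+\vartheta}\mathsf a$. Both exponents are negative by \eqref{uq}, which proves the claim.

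For fixed $n$ and $h\to0$, the elementary energy estimate based on \eqref{dE} gives
\[\|u^n(t'+h)-\Psi_h(u^n(t'))\|_{\Hm}\le(1+O_n(h))\int_{t'}^{t'+h}\|f_n\|_{\Hm}.\]
Divide $[0,t]$ into short steps and propagate each error by \eqref{lip}. For $t$ less than a time that depends only on $\|u\|_{L^\infty_TH^s}$, we obtain
\[\|u^n(t)-\Psi_t(P_{\le n}u_0)\|_{\Hm}\le2\|B_n(u_0,u_0)\|_{\Hm}+2\|f_n\|_{L^1_T\Hm}\longrightarrow0 .\]
Hence $u$ coincides, for such $t$, with the solution constructed above. Repeating the argument covers $[0,T]$. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{lens}}

Here $\omega(\xi)=\xi|\xi|^\alpha$ and $\sigma=0$. Put $s_*=\frac56-2\alpha$, and fix $\beta\in(\frac{1-\alpha}2,s-\frac{1-\alpha}4)$. Let $\eta>0$ be small and $\gamma=s-\frac{1-\alpha}4-\frac\eta4$. We write $\delta_*$ for positive exponents that do not depend on $\eta$. Thus $N^{-\delta_*}$ absorbs factors $N^{O(\eta)}$.

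Suppose that the conclusion fails for some $T,r,\Lambda$. Then $\|b\|_{L^2}$ is bounded for all smooth solutions with $\|u_0\|_{H^s}\le r$. The argument of Section \ref{apriori} therefore applies without Proposition \ref{stri}. After decreasing $T$ and increasing $\Lambda$, these solutions exist on $[0,T]$ and satisfy \eqref{boot} and \eqref{lip}.

\subsection{The initial data}
Let $\mathcal U$ be a real solution of the linear equation with $\hat{\mathcal U}(0,\cdot)\in C_c^\infty(\R\setminus\{0\})$, and let $\mathcal V(y)=\int\mathcal U^3(-y,x)\,dx$. The phase $\sum\omega(k_j)$ has no critical point on $\{k_1+k_2+k_3=0,\ k_j\ne0\}$. Hence $\mathcal V$ is a Schwartz function. We choose $\mathcal U$ with $\mathcal V(0)<0$ and multiply it by a large constant. Then $-\frac12\p_y^2+\mathcal V$ has an eigenvalue $\lambda_0<0$, with a normalized Schwartz eigenfunction $\varphi$.

For large dyadic $N$, put $c=\omega'(N)$, $\lambda_1=\frac16(1-\alpha)(4-\alpha)$ and
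\begin{gather*}
K=N^{\frac{1-\alpha}2+\eta},\qquad E=\omega''(N)K^2\sim N^{2\eta},\qquad\mu^{1+\alpha}=cK,\\
m=\lfloor N^{6\eta}\rfloor,\qquad\tau=T/m,\qquad\lambda_1Nh^3=\tau Ec^3\mu .
\end{gather*}
Let $I_j=[(j-1)\tau,j\tau]$, with midpoint $t_j$, and define
\[u^0=h\,\mathcal U(\mu^{1+\alpha}t,\mu x),\qquad\ul=\sum_{j=1}^mu^0(t-t_j,x-ct_j).\]
Then $\mu=N^{\frac12+O(\eta)}$ and $\|\ul\|_{L^2}\le N^{O(\eta)}\mu^{-s_*}$. Let $u$ be the solution with data
\[u_0=\ul(0)+2\mathsf A\operatorname{Re}(\chi(D)G_0),\qquad\mathsf A=N^{-s-\frac\eta8},\]
where $G_0$ is chosen below with $\|G_0\|_{L^2}\sim1$. Since $s<s_*$, we have $\|u_0\|_{H^s}\to0$. Since $s>\frac34-\alpha$, the sequence
\[e_\nu=N^{C\eta}\mu^{-s_*}(1+\nu/\mu)^{-\frac23}\]
is an envelope. The envelope $e_1(1+\nu/\mu)^{-3}+\mathsf A(1+\nu/N)^{-3}$ shows that $m_N\lesssim\mathsf A$.

\subsection{The low frequencies evolve linearly}
By \eqref{lip} with $v_0=0$, we have $\|\p_x^{-1}u_\nu\|_{L^\infty}\lesssim\mu^{-1/2}e_1$ for $\nu\ge2$. Duhamel's formula gives the better bound $e_1^2$ for $\nu=1$.

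Apply Proposition \ref{phase} at a frequency $N'$ with $\mu\lesssim N'\le N$. Choose $\phi=x\xi-t\omega(\xi)+\p_x^{-1}q$, so that $R=\p_x^{-1}(FJ)$. We estimate the primitives of the linear terms as above, and all other terms in $L^1_x$. Up to logarithms, the terms of $q$ and those of type I give $N'^{1-\alpha}\mu^{-1/2}e_1$. After integration in time, those of type II give
\[\theta^{-2}N'^{1-3\alpha}\sup_\nu\nu^{1+\alpha-\beta}e_\nu^2\lesssim\theta^{-2}N^{O(\eta)}(N'/\mu)^{1-\alpha}\mu^{-\frac16+\frac{5\alpha}2}.\]
The last exponent is negative because $\alpha<\frac1{15}$. For small $\epsilon$ we conclude that
\begin{equation}\label{prim}
\|\p_x^{-1}q\|_{L^\infty_TL^\infty}+\|R\|_{L^1_TL^\infty}\lesssim(N'/\mu)^{1-\alpha}N^{-\delta_*}.
\end{equation}
Here the supremum over $\xi$ is taken together with that over $x$, and each $\xi$-derivative gains $1/N'$.

First take $N'\sim\mu$, with $\epsilon$ independent of $\eta$. Then $\psi^0=e^{i(x\xi-t\omega(\xi))}(1+O_\xi(N^{-\delta_*}))$. By \eqref{eqU},
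\[\frac d{dt}\cro{U,\psi^0}=\cro{f+g,\psi^0}+\cro{U,(iR+O_\xi(\rho))\psi^0}.\]
By Lemma \ref{osc}(iii) and \eqref{prim}, this is $O(N^{-\delta_*}e_1)$ in $L^1_TL^2(\chi\,d\xi)$. Hence $\hat u(t)-e^{-it\omega}\hat u_0$ is $O(N^{-\delta_*}e_1)$ in $L^2(|\xi|\sim\mu)$. Conservation of the $L^2$ norm then gives $\|u-\ul\|_{L^\infty_TL^2}\lesssim N^{-\delta_*}e_1$. Taking the geometric mean with the envelope bound, we get
\begin{equation}\label{close}
\|P_\nu(u-\ul)\|_{L^\infty_TL^2}\lesssim N^{-\delta_*}e_\nu(1+\nu/\mu)^{\frac13}.
\end{equation}

\subsection{Computation of the force}
From now on $N'=\xi=N$ and $\epsilon=\eta$. Denote by $q^{(n)}$ and $F^{(n)}$ the parts of degree $n$ of $q$ and $\tilde F$, and also their symmetrized symbols. Let $\mathsf F(t,y)=F^{(3)}[u^0](t,ct+y)$, where the bracket means that $u$ is replaced by $u^0$. By Plancherel's theorem, $\int_\R|u^0(t,ct+y)|^2dt\lesssim h^2/(c\mu)$. So Proposition \ref{phase}(d) gives
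\begin{equation}\label{F1}
\sup_y\int_\R|\p_y^l\mathsf F|\,dt\lesssim\tau N^{3\eta}K^{1+l},\qquad l\le2 .
\end{equation}
We claim that, for $|y|\le1$ and all $j$,
\begin{equation}\label{F2}
\int_{I_j}|F(t,ct+y)-\mathsf F(t-t_j,y)|\,dt+\int_{|t|\ge\tau/2}|\mathsf F(t,y)|\,dt\lesssim N^{-\delta_*}K .
\end{equation}

By \eqref{ray}, the terms of type I contribute $\lessapprox N^{1-\alpha}\mu^{-1/2}e_1=N^{\frac13+O(\eta)}$, which is acceptable. A term of type II contributes at most
\[N^{1-4\alpha+O(\eta)}\mu_1^{\frac32+\alpha}e_{\mu_1}^3\lesssim N^{O(\eta)}K(1+\mu_1/\mu)^{-\frac13}.\]
This holds whichever of the first three inputs is put in $L^\infty$. A fourth input gains $\|u_\nu\|_{L^\infty}\lesssim N^{-\delta_*}$. By \eqref{close}, we may replace $u$ by $\ul$ in the cubic terms.

Next, truncate the measures that represent the symbols at the radius $c\tau/4$. This has relative cost $(c\tau)^{-1/2}\le N^{-\delta_*}$. By nonstationary phase, $u^0$ decays rapidly, at scale $1/\mu$, outside $|x|\lesssim\mu^\alpha|t|$. Moreover $\mu^\alpha\le N^{-\delta_*}c\tau$. Along the line $x=ct+y$, the truncated operators therefore see the $j$-th pulse only for $t\in I_j$, up to negligible errors. This proves \eqref{F2}.

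Integrating $\mathsf F$ over $t\in\R$ restricts its symbol to the surface
\begin{equation}\label{surf}
c\,k=\omega(k_1)+\omega(k_2)+\omega(k_3),\qquad k=k_1+k_2+k_3,\quad|k_j|\sim\mu .
\end{equation}
There $|k|\ll\mu$, so $|k-k_j|\sim\mu$, and $|k|\sim K$ by Lemma \ref{res}. Put $\ell(k)=|k|^\alpha/c$ and $\varsigma=\ell(\mu)=K/\mu\le N^{-\delta_*}$.

The symbols of \eqref{defE} vanish up to $O(N^{-20})$, and we omit such errors. Also $F^{(1)}$ and $F^{(2)}$ have output frequency $\lesssim1$. The linear part of \eqref{defE} thus gives $q^{(1)}(k)=-N/(c-|k|^\alpha)$ for $1\ll|k|\lesssim\mu$. For $|a|,|a'|\sim\mu$ and $|a+a'|\gg1$, the quadratic part gives
\begin{multline*}
\Big(c-\frac{\omega(a)+\omega(a')}{a+a'}\Big)q^{(2)}(a,a')\\=\tfrac12\big(q^{(1)}(a+a')-q^{(1)}(a)-q^{(1)}(a')-\omega''(N)q^{(1)}(a)q^{(1)}(a')\big).
\end{multline*}
Since $\omega''(N)=\alpha c/N$, we get $q^{(2)}=\frac{N}{c^2}(\frac{1-\alpha}2+O(\varsigma))$. More precisely, on \eqref{surf},
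\[q^{(2)}(k_j,k-k_j)=\frac N{c^2}\Big(\frac{1-\alpha}2\big(1+(3+\alpha)\ell(k_j)\big)-\frac{\ell(k)}2+O(\varsigma^2)\Big).\]

Now consider the cubic part of \eqref{defE} on the surface \eqref{surf}. The symbol of $(\cD_1+c\p_x)q^{(3)}$ vanishes there. We have $\sum_j(k-k_j)=2k$ and $\sum_j(k-k_j)\ell(k_j)=-k(1+O(\varsigma))$. Hence $\cD_2q^{(2)}$ has symbol
\[-\frac i3\sum_j(k-k_j)\,q^{(2)}(k_j,k-k_j)=\frac{ikN}{c^2}\Big(\frac{(1-\alpha)(1+\alpha)}6+O(\varsigma)\Big).\]
The remaining part is $\p_x\big((u+\omega''(N)q^{(1)})q^{(2)}+\frac16\omega'''(N)(q^{(1)})^3\big)$, whose symbol is
\[\frac{ikN}{c^2}\Big(\frac{(1-\alpha)^2}2+\frac{\alpha(1-\alpha)}6+O(\varsigma)\Big).\]
Adding these, we find that $F^{(3)}=ikNc^{-2}(\lambda_1+O(\varsigma))$ on \eqref{surf}.

The measure against which this symbol is integrated has mass $O(h^3/(c\mu))$. Moreover,
\[\int_\R(u^0)^3(t,ct+y)\,dt=\frac{h^3}{c\mu}\int_\R\mathcal U^3(\varsigma x-Ky,x)\,dx .\]
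By the choice of $h$, it follows that
\begin{equation}\label{F3}
\int_\R\mathsf F(t,y)\,dt=\tau EK\,\mathcal V'(Ky)+O(N^{-\delta_*}K)\qquad\text{for }|Ky|\le3N^\eta .
\end{equation}

\subsection{A trapped wave}
For $t\in I_j$ let $W(t,y)=\int_0^y\mathsf F(t-t_j,y')\,dy'$. Let $\overline W(y)$ be its mean over $I_j$, which does not depend on $j$. By \eqref{F2} and \eqref{F3},
\[\overline W(y)=E(\mathcal V(Ky)-\mathcal V(0))+O(N^{-\delta_*})\qquad\text{for }|Ky|\le3N^\eta .\]
The real function $\Theta=\int_0^t(W-\overline W)\,dt'$ vanishes at the multiples of $\tau$. So \eqref{F1} gives $|\p_y^l\Theta|\lesssim\tau N^{3\eta}K^l$ for $1\le l\le3$. Define
\[a(t,y)=K^{\frac12}e^{-i\Theta}\varphi(Ky)\varphi_0(N^{-\eta}Ky).\]
Since $E\tau N^{3\eta}\lesssim N^{-\eta}$, we have, in $L^\infty_TL^2$,
\begin{equation}\label{env}
\p_ta-\tfrac i2\omega''(N)\p_y^2a+iWa=iE(\lambda_0-\mathcal V(0))a+o(1).
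\end{equation}

Let $Y=\p_\xi\phi=x-ct+\p_x^{-1}\p_\xi q$, and $G=a(t,Y)\psi^1$. The function $G(0)$ depends only on the frequencies $\lesssim M$ of $u_0$, that is, on $\ul(0)$. We may therefore take $G_0=G(0)$.

Differentiating the definition of $R$ in $\xi$ gives $(\p_t+c_*\p_x)Y=\p_\xi(R+\cR)$. By \eqref{prim}, this is $O(N^{-\delta_*}/K)$ in $L^1_TL^\infty$, and also $|Y-(x-ct)|\lesssim N^{-\delta_*}/K$. Further, $|J-1|+|q|/N\lessapprox N^{-\alpha}$. Since $\p_xR=FJ$, the bounds \eqref{F1} and \eqref{F2} show that, on the support of $G$,
\[R(t,x)=R(t,ct)+W(t,Y)+o(1)\qquad\text{in }L^1_TL^\infty .\]
Proposition \ref{phase}(c), Lemma \ref{comm} and \eqref{env} now yield
\[(\p_t+iH^1)G=i\lambda(t)G+o(1)\qquad\text{in }L^1_TL^2,\]
where $\lambda(t)$ is real.

Let $v$ be the wave of Lemma \ref{wave}. Since $H^1$ is symmetric and $m_N\lesssim\mathsf A$, \eqref{v1} shows that $|\cro{v(t),G(t)}|=|\cro{v(0),G_0}|+o(\mathsf A)$. Using \eqref{v1} again, we obtain
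\[|\cro{\chi(D)u(t),G(t)}|=\mathsf A\big(\|\chi(D)G_0\|_{L^2}^2+o(1)\big)\gtrsim\mathsf A .\]
The last inequality holds because $\|(D-N)G_0\|_{L^2}=o(N)$. As $\|G(t)\|_{L^1}\lesssim K^{-1/2}$, we have $\|\chi(D)u(t)\|_{L^\infty}\gtrsim\mathsf AK^{1/2}$ for every $t\in[0,T]$. Therefore
\[\|u\|_{L^2_TW^{\gamma,\infty}}\gtrsim N^\gamma\mathsf AK^{\frac12}=N^{\frac\eta8}\longrightarrow\infty .\]
This contradicts our assumption, and proves Theorem \ref{lens}. \qed

\end{document}
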